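# Least squares without convexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** A vector is observed in Gaussian noise and is known to lie in a given closed set. Its maximum likelihood estimate is the nearest point of the set. For convex sets, a theorem of Chatterjee says that no estimator can be better at every parameter value by more than a universal factor. The sets that arise in matching, synchronization, sparse and low-rank estimation and coding are not convex, and for them the optimality of maximum likelihood has been examined one model at a time. We prove three general results: (a) on an arbitrary set, and with an arbitrary nonnegative penalty, least squares cannot be beaten everywhere by more than a factor $34/\varepsilon$ by an estimator whose noise is larger by a factor $1+\varepsilon$; (b) on every set with a transitive group of isometries, least squares attains the information-theoretic threshold for accurate recovery; and (c) the extra noise is necessary, and the order $1/\varepsilon$ is exact. Part (b) is then applied to geometric planted matching and to the decoding of linear codes.

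## 1. Theory

### 1.1. The setup

We write $Z$ for a standard Gaussian vector in $\mathbb R^n$, $\gamma$ for its law and $\|\cdot\|$ for the Euclidean norm. The data are $Y=\mu+\sigma Z$, where $\mu$ is known to lie in a set $T$. An estimator is a Borel map $g:\mathbb R^n\to\mathbb R^n$, and its risk is

$$R_\sigma(g,\mu):=\mathbb E\|g(\mu+\sigma Z)-\mu\|^2 .$$

The Bayes risk of a prior $\pi$ and the minimax risk of $T$ are

$$b_\sigma(\pi):=\inf_g\int R_\sigma(g,\mu)\,d\pi(\mu),\qquad M_\sigma(T):=\inf_g\sup_{\mu\in T}R_\sigma(g,\mu).$$

Both are nondecreasing in $\sigma$, because noise can always be added to the data.

Let $\psi:\mathbb R^n\to[0,\infty]$ be lower semicontinuous and not identically infinite, and put $T=\{\psi<\infty\}$. The least squares estimator (LSE) with penalty $\psi$ is

$$h(y)\in\operatorname*{argmin}_{x}\Big(\tfrac12\|y-x\|^2+\psi(x)\Big).\tag{1}$$

The minimizer exists, and it is unique for almost every $y$ (Lemma 4.3). If $\psi$ vanishes on a closed set $T$ and is infinite elsewhere, then $h(y)$ is the nearest point of $T$, which is the maximum likelihood estimate. We call this the LSE on $T$. Estimators that penalize rank or the number of nonzero coordinates are also of the form (1).

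The convex case is well understood. Chatterjee [3] located the error of the LSE at the maximum of a concave function built from localized Gaussian suprema. He showed that the LSE can be far from minimax; see also Birgé and Massart [1] and Prasadan and Neykov [19]. He also showed that it is *admissible up to a universal constant*: for every $g$ there is a $\mu\in T$ with $R_1(h,\mu)\le C R_1(g,\mu)$. Chen, Guntuboyina and Zhang [4] extended this to convex penalties. Kur, Putterman and Rakhlin [15] gave a shorter proof by a fixed point theorem, and a version for random design.

These arguments use the concavity just mentioned, or the fact that $h$ is a contraction. Both properties fail without convexity. For arbitrary sets, the closest result we know is that of Zadik [25]; see also Pathak and Zhivotovskiy [18]. It compares the risk of the LSE with the Bayes risk after integration over all noise levels, and does not give a comparison at a specified level.

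A separate literature studies particular nonconvex sets with many symmetries. Maximum likelihood is known to reach the information-theoretic limit in Gaussian graph matching (Wu, Xu and Yu [24]), phase synchronization (Gao and Zhang [9]), tensor PCA (Jagannath, Lopatto and Miolane [12]) and sparse tensor PCA with Bernoulli spikes (Corinzia et al. [5]). Each of these proofs relies on calculations specific to its model.

Two questions arise. Does admissibility up to a constant survive the loss of convexity? And is the success of maximum likelihood in symmetric models a general law? To our knowledge both have been open. We answer them below.

### 1.2. Main result

The first question has a negative answer as it stands (Section 1.4). The answer becomes positive when the competitor faces slightly more noise. Multiplying the noise by $1+\varepsilon$ is the same as discarding a fraction of about $2\varepsilon$ of a large sample.

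**Theorem 1.1.** *Let $\psi$, $T$ and $h$ be as in (1), and let $\eta>0$. There is a probability measure $\pi$ on $T$, with finite second moment, such that for all $0<\varepsilon\le1$,*

$$\int R_1(h,\mu)\,d\pi(\mu)\le\frac{34}{\varepsilon}\big(b_{1+\varepsilon}(\pi)+\eta\big).\tag{2}$$

*Consequently, for every estimator $g$ and every such $\varepsilon$, there is a $\mu\in T$ with*

$$R_1(h,\mu)\le\frac{34}{\varepsilon}\big(R_{1+\varepsilon}(g,\mu)+\eta\big).$$

*If $T$ is compact, both statements hold with $\eta=0$.*

The constant does not depend on the dimension, the set or the penalty. We have not tried to optimize it.

The extra noise is invisible in the convex theory for a simple reason. For the LSE on a convex set, $\|h(\mu+\sigma Z)-\mu\|/\sigma$ is nonincreasing in $\sigma$, so $R_1(h,\mu)\le4R_{1/2}(h,\mu)$. Applying Theorem 1.1 at noise level $1/2$ with $\varepsilon=1$ gives back the admissibility theorem of [3], apart from the term $\eta$. On a nonconvex set the risk can change by an enormous factor when the noise changes by one percent.

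### 1.3. The LSE is nearly minimax on every homogeneous set

Call a nonempty closed set $T$ *homogeneous* if, for all $x,x'\in T$, some isometry of $\mathbb R^n$ maps $T$ onto itself and $x$ to $x'$. The following sets are homogeneous:

- all reorderings of a given point cloud, with or without an unknown rotation;
- all matrices $\Pi A\Pi^{\top}$, where $A$ is given and $\Pi$ is a permutation matrix;
- all arrays $(g_ug_v^{-1})$ indexed by the edges of a given graph, where the $g_u$ belong to a compact group of orthogonal matrices;
- all tensors $x^{\otimes p}$, where $x$ has exactly $k$ nonzero entries, each equal to $\pm1$;
- binary linear codes written in $\pm1$ notation, and lattices.

**Corollary 1.2.** *Let $h$ be the LSE on a homogeneous set $T$. For all $\mu\in T$, $\sigma>0$ and $0<\varepsilon\le1$,*

$$M_\sigma(T)\le R_\sigma(h,\mu)\le\frac{34}{\varepsilon}\,M_{(1+\varepsilon)\sigma}(T).$$

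This answers the second question. Take any sequence of homogeneous sets and any scale $a_k$ on which errors are to be measured. If some estimator has maximum risk $o(a_k)$ at noise level $\sigma_k$, then the LSE has risk $o(a_k)$ at noise level $(1-\varepsilon)\sigma_k$, for every fixed $\varepsilon\in(0,1)$. The two thresholds thus agree to first order, whether or not they can be computed. For instance, in the symmetric models where Niles-Weed and Zadik [17] found an all-or-nothing transition for the Bayes estimator, the LSE recovers the signal throughout the "all" phase.

The counterexample in [3] shows that homogeneity cannot simply be dropped. Also, because a constant factor is lost, the corollary does not address the weaker goal of achieving a nontrivial correlation with the signal.

### 1.4. The extra noise cannot be dispensed with

**Proposition 1.3.** *For every $0<\varepsilon\le1$ there are a compact homogeneous set $T$ and an estimator $g$ such that the LSE on $T$ satisfies*

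$$R_1(h,\mu)\ge\frac{1}{20\varepsilon}R_{1+\varepsilon}(g,\mu)\ge\frac1{20\varepsilon}R_1(g,\mu)>0\qquad\text{for all }\mu\in T.$$

So the best factor in Theorem 1.1 and Corollary 1.2 lies between $1/(20\varepsilon)$ and $34/\varepsilon$. Letting $\varepsilon\to0$ shows that, at equal noise levels, maximum likelihood can be worse than another estimator at every parameter value by an arbitrarily large factor.

### 1.5. Denoising by optimal transport

Our method also gives a result about arbitrary priors. Suppose that $\pi$ has a finite second moment. By Brenier's theorem [2], the optimal coupling of $\pi*\gamma$ and $\pi$ for the quadratic cost is induced by a map $h_\pi$. This map sends the law of the data to the law of the signal.

**Theorem 1.4.** *For every such $\pi$ and every $0<\varepsilon\le1$,*

$$\int R_1(h_\pi,\mu)\,d\pi(\mu)\le\frac{34}{\varepsilon}\,b_{1+\varepsilon}(\pi).$$

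Other denoisers with output law $\pi$ are known to be nearly Bayes. One may sample from the posterior, or transport the posterior mean as in Freirich, Michaeli and Meir [8] and García Trillos and Sen [10]. Posterior sampling corresponds to entropically regularized transport; compare Rigollet and Weed [20]. Theorem 1.4 concerns the unregularized map applied directly to the data.

## 2. Examples

We give two applications of Corollary 1.2. Their proofs are at the end of Section 4.

### 2.1. Geometric planted matching

Let $X_1,\dots,X_N$ be independent standard Gaussian vectors in $\mathbb R^d$. We observe these points together with

$$Y_i=X_{\tau(i)}+\sigma Z_i,\qquad i=1,\dots,N,$$

where $\tau$ is an unknown permutation and the $Z_i$ are independent standard Gaussian vectors. The maximum likelihood estimate $\hat\tau$ minimizes $\sum_i\|Y_i-X_{\hat\tau(i)}\|^2$. It is computed by solving a linear assignment problem.

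Kunisky and Niles-Weed [14] studied when $\hat\tau$ makes $o(N)$ mistakes. For $d\sim a\log N$ they proved that it does so if

$$\sigma^2<\frac1{(2e^{1/a}-1)^2-1},$$

which is where a first moment count of augmenting cycles stops working. Dai, Cullina and Kiyavash [7] reached the information-theoretic limit in the high-dimensional regime in which each coordinate carries little information. The next theorem includes logarithmic dimension. Put

$$\mathcal C:=\frac d2\log(1+\sigma^{-2}).$$

**Theorem 2.1.** *Let $d$ and $\sigma$ depend on $N$, with $\liminf d/\log N>0$. If $\liminf\mathcal C/\log N>1$, then the expected fraction of indices with $\hat\tau(i)\ne\tau(i)$ tends to zero. If $\limsup\mathcal C/\log N<1$ and $\tau$ is uniformly random, then no estimator has this property.*

For $d\sim a\log N$ the threshold is therefore $\sigma^2=1/(e^{2/a}-1)$. This exceeds the bound above for every $a$. The impossibility half is standard (see Wang, Wu, Xu and Yolou [23]) and is included to show that the first half is sharp.

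### 2.2. Decoding linear codes

Let $T$ be a subgroup of $\{-1,1\}^n$ under coordinatewise multiplication. A uniformly chosen element is sent through the Gaussian channel. Let $\beta_{\rm ML}(\sigma)$ be the expected fraction of wrong coordinates in the nearest codeword. Let $\beta_{\rm bit}(\sigma)$ be the same quantity for the decoder that takes the more probable value of each coordinate separately, which is optimal for this criterion.

A codeword sampled from the posterior has at most twice the optimal bit error rate; see Kudekar et al. [13]. For the most likely codeword we obtain the following.

**Corollary 2.2.** *For every binary linear code, every $\sigma>0$ and every $0<\varepsilon\le1$,*

$$\beta_{\rm bit}(\sigma)\le\beta_{\rm ML}(\sigma)\le\frac{34}{\varepsilon}\,\beta_{\rm bit}\big((1+\varepsilon)\sigma\big).$$

In particular, the two decoders have the same threshold for vanishing bit error rate along every sequence of linear codes. No assumption on the minimum distance or the weight distribution is needed.

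## 3. Proof sketches

The starting point is the method of [3]. For the LSE on a set $T$ and $Y=\mu+Z$, consider

$$F_\mu(t)=\sup_{x\in T,\ \|x-\mu\|\le t}Z\cdot(x-\mu)-\frac{t^2}{2}.$$

The maximum of $F_\mu$ equals $\frac12(\|Y-\mu\|^2-\|Y-h(Y)\|^2)$, with or without convexity. It measures how much the LSE overfits. To prove admissibility, Chatterjee selects a point at which the expected localized supremum is nearly largest, and takes as prior the law of the maximizer of the Gaussian process near that point. He then draws a second point from the posterior, and uses Gaussian concentration to show that the two points are far apart. Concavity is what allows the suprema at different points to be compared.

We keep this plan, but repeat the passage from a point to the law of the maximizer until the law stops changing. That is, we take $\pi$ to be invariant for the Markov chain $\mu\mapsto h(\mu+Z)$. This is a fixed point in the space of priors, whereas the fixed point in [15] is a point of $T$. The expected maxima of $F_\mu$ before and after one step now agree on average, so they cancel and need not be compared.

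Let $\mu\sim\pi$ and $\nu=h(Y)$, so that $\nu\sim\pi$ too. We would like to say that the data cannot distinguish $\nu$ from $\mu$. This is not literally true, because $\nu$ has been fitted to the noise. To undo the fitting, observe $\nu$ in fresh noise and draw $\nu'$ from the resulting posterior. Then $\mathbb E\|\nu-\nu'\|^2=2\delta^2$, where $\delta^2=b_1(\pi)$. Moreover, $\nu'$ carries no more information about $Y$ than $\mu$ does.

Let $D$ be the expected amount by which the log-likelihood of $\nu'$ falls short of that of $\mu$. The information bound implies that $Y-\nu'$ is within relative entropy $D$ of a standard Gaussian vector. Gaussian concentration, in the transport form that goes back to Marton [16] and Talagrand [21], shows that $Y$ can then be made exactly Gaussian around $\nu'$ by moving it a distance $\sqrt{2D}$. Since the expected maxima cancel, this gives $D\le2\delta\sqrt D$. Thus $\nu'$ ties with $\mu$ up to an error $4\delta^2$.

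Finally, increase the noise. A rival at squared distance $B$ that ties with the truth at noise level $1$ gains about $\varepsilon B/2$ on it at level $1+\varepsilon$. So the mutual information must drop by at least about $\varepsilon B/2-4\delta^2$. The derivative of mutual information is half the Bayes risk, and hence $\varepsilon B$ is at most a constant multiple of $b_{1+\varepsilon}(\pi)$.

For unbounded $T$ an invariant law need not exist. We then average the laws of the chain with geometric weights, and show that the resulting errors vanish.

## 4. Proofs

We write $\mathrm{KL}$ for relative entropy and $I(\cdot\,;\cdot)$ for mutual information, with natural logarithms. The data processing inequality, the concavity of mutual information in the input law, the Gaussian capacity bound and Fano's inequality may be found in [6]. We also use the Gibbs variational inequality

$$\log\int e^H\,d\pi\ge\int H\,dQ-\mathrm{KL}(Q\,\|\,\pi).\tag{3}$$

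Two further results are quoted from the literature.

**Lemma 4.1** (Talagrand [21]). *Let $Q$ be a probability measure on $\mathbb R^n$ and let $a\in\mathbb R^n$. There is a coupling $(Y,\tilde Y)$ of $Q$ and $N(a,\mathrm{Id})$ with*

$$\mathbb E\|Y-\tilde Y\|^2\le2\,\mathrm{KL}\big(Q\,\|\,N(a,\mathrm{Id})\big).$$

Optimal couplings can be chosen measurably [22, Corollary 5.22], so this lemma may be applied conditionally.

**Lemma 4.2** (Guo, Shamai and Verdú [11]). *Let $X\sim\pi$ have a finite second moment and be independent of $Z$. Then $I_\pi(s):=I(X;\sqrt s\,X+Z)$ has derivative $\frac12b_{1/\sqrt s}(\pi)$ for $s>0$.*

Since $b_\sigma$ is nondecreasing in $\sigma$, it follows that

$$I_\pi(1)-I_\pi(t^2)\le\tfrac12(1-t^2)\,b_{1/t}(\pi),\qquad0<t<1.\tag{4}$$

The next fact is elementary.

**Lemma 4.3.** *The minimum $\Phi(y)$ in (1) is attained, and the minimizer is unique for almost every $y$. For every $x_0\in T$,*

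$$0\le\Phi(y)\le\tfrac12\|y-x_0\|^2+\psi(x_0).$$

*Proof.* The function being minimized is lower semicontinuous and tends to infinity, so the minimum is attained. The bounds are immediate. The function

$$\tfrac12\|y\|^2-\Phi(y)=\sup_x\big(y\cdot x-\tfrac12\|x\|^2-\psi(x)\big)$$

is finite and convex, and every minimizer in (1) is a subgradient of it at $y$. A finite convex function is differentiable almost everywhere. ∎

The following inequality is the core of the paper. On a first reading one may take $\rho=1$ and $\Delta=0$, so that $\pi'=\pi$ and $\xi=0$.

**Proposition 4.4.** *Let $\mu\sim\pi$ be independent of $Z$, let $Y=\mu+Z$, and let $\nu$ be a Borel function of $Y$ with law $\pi'$. Suppose that $\pi$ has a finite second moment, and that $\rho\in(0,1]$ and $\Delta\ge0$ satisfy the following conditions.*

*(i) $\rho\pi'\le\pi$ as measures.*

*(ii) For every random vector $\tilde Y$ with law $\pi'*\gamma$, coupled to $(Y,\nu)$ in any way,*

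$$\mathbb E\|Y-\nu\|^2\le\mathbb E\|\tilde Y-\nu\|^2+2\Delta.$$

*Put $\xi:=\Delta+\log(1/\rho)+(1-\rho)I_{\pi'}(1)$. Then for $0<\varepsilon\le1$,*

$$\mathbb E\|\nu-\mu\|^2\le\frac1\varepsilon\Big(\frac{34\,b_{1+\varepsilon}(\pi)}{\rho}+22\,\xi\Big).$$

*Proof.* By (i), $\pi'$ also has a finite second moment. Write

$$b:=b_{1+\varepsilon}(\pi),\qquad\delta^2:=b_1(\pi'),\qquad\kappa:=(1-\rho)I_{\pi'}(1).$$

Condition (i) gives $\rho\delta^2\le b_1(\pi)\le b$. Together with the concavity of mutual information, it also gives $I_\pi(1)\ge\rho I_{\pi'}(1)$. Thus

$$\delta^2\le b/\rho,\qquad I_{\pi'}(1)\le I_\pi(1)+\kappa.\tag{5}$$

Let $Z'$ be a standard Gaussian vector independent of $(\mu,Z)$, and put $V=\nu+Z'$. Draw $\nu'$ from the conditional law of $\nu$ given $V$, independently of everything else given $V$. Then $\nu'\sim\pi'$. Since $\nu$ and $\nu'$ are conditionally independent and identically distributed given $V$,

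$$\mathbb E\|\nu-\nu'\|^2=2\delta^2.\tag{6}$$

The sequence $(\mu,Z)\to\nu\to V\to\nu'$ is a Markov chain. By data processing and (5),

$$I(Y;\nu')\le I\big((\mu,Z);\nu'\big)\le I(\nu;V)=I_{\pi'}(1)\le I_\pi(1)+\kappa.\tag{7}$$

Define

$$B:=\mathbb E\|\nu'-\mu\|^2,\qquad D:=\tfrac12\big(\mathbb E\|Y-\nu'\|^2-n\big)=\tfrac12B-\mathbb E\big[Z\cdot(\nu'-\mu)\big].\tag{8}$$

We first bound $D$. Let $\varphi$ be the standard Gaussian density and $p$ the density of $Y$. By (7), $Y$ has a conditional density $q(\cdot\mid\nu')$ given $\nu'$. Let $K$ be the expected relative entropy of this conditional law with respect to $N(\nu',\mathrm{Id})$. Then

$$
\begin{aligned}
K&=\mathbb E\log\frac{q(Y\mid\nu')}{p(Y)}+\mathbb E\log\frac{p(Y)}{\varphi(Y-\mu)}+\mathbb E\log\frac{\varphi(Y-\mu)}{\varphi(Y-\nu')}\\
&=I(Y;\nu')-I_\pi(1)+D,
\end{aligned}
$$

and all three terms are finite. Therefore (7) gives

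$$K\le D+\kappa.\tag{9}$$

Apply Lemma 4.1 conditionally on $\nu'$. After enlarging the probability space, we obtain a vector $\tilde Y$ whose conditional law given $\nu'$ is $N(\nu',\mathrm{Id})$, and for which $\mathbb E\|Y-\tilde Y\|^2\le2K$. In particular, $\tilde Y\sim\pi'*\gamma$ and $\mathbb E\|\tilde Y-\nu'\|^2=n$. Take expectations in the identity

$$\|Y-\nu\|^2-\|\tilde Y-\nu\|^2=\|Y-\nu'\|^2-\|\tilde Y-\nu'\|^2-2(Y-\tilde Y)\cdot(\nu-\nu').$$

Condition (ii), the Cauchy–Schwarz inequality and (6) give

$$D\le\Delta+\mathbb E\big[(Y-\tilde Y)\cdot(\nu-\nu')\big]\le\Delta+2\delta\sqrt K\le\Delta+2\delta^2+\tfrac12K.$$

Combining this with (9), we get

$$D\le4\delta^2+2\Delta+\kappa.\tag{10}$$

We next bound $B$. Put $t=1/(1+\varepsilon)$. By the definition of mutual information,

$$-I_\pi(t^2)=\mathbb E\log\int\exp\Big(t\,Z\cdot(x-\mu)-\frac{t^2}2\|x-\mu\|^2\Big)\,d\pi(x).$$

Apply (3) for each $(\mu,Z)$, taking $Q$ to be the conditional law of $\nu'$ given $(\mu,Z)$. By (7) and (i),

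$$\mathbb E\,\mathrm{KL}(Q\,\|\,\pi)=I\big((\mu,Z);\nu'\big)+\mathrm{KL}(\pi'\,\|\,\pi)\le I_\pi(1)+\kappa+\log(1/\rho).$$

Using (8), we obtain

$$-I_\pi(t^2)\ge t\big(\tfrac12B-D\big)-\tfrac12t^2B-I_\pi(1)-\kappa-\log(1/\rho).$$

Rearrange this inequality and insert (4) and (10). The result is

$$\tfrac12t(1-t)B\le\tfrac12(1-t^2)\,b+4t\delta^2+2\xi.$$

Since $\varepsilon\le1$, this and (5) yield

$$B\le(2+\varepsilon)\,b+\frac{8(1+\varepsilon)}{\varepsilon}\,\delta^2+\frac{4(1+\varepsilon)^2}{\varepsilon}\,\xi\le\frac1\varepsilon\Big(\frac{19b}{\rho}+16\xi\Big).$$

Finally, $\|\nu-\mu\|^2\le\frac43\|\nu'-\mu\|^2+4\|\nu-\nu'\|^2$. By (5) and (6),

$$\mathbb E\|\nu-\mu\|^2\le\tfrac43B+8\delta^2\le\frac1\varepsilon\Big(\frac{100\,b}{3\rho}+\frac{64}3\,\xi\Big),$$

which implies the claim. ∎

The results of Section 1 can now be deduced, beginning with the easiest.

*Proof of Theorem 1.4.* Take $\nu=h_\pi(Y)$, so that $\pi'=\pi$. If $\tilde Y\sim\pi*\gamma$, then $(\tilde Y,\nu)$ is a coupling of $\pi*\gamma$ and $\pi$, and $(Y,\nu)$ is the optimal one. So Proposition 4.4 applies with $\rho=1$ and $\Delta=0$. ∎

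*Proof of Theorem 1.1.* Let $\Phi$ be as in Lemma 4.3, and put $u(x):=\mathbb E\,\Phi(x+Z)\ge0$. For the LSE on a set, $n/2-u(\mu)$ is the expected maximum of the function $F_\mu$ of Section 3.

Suppose that $\mu\sim\pi$ and $\nu=h(Y)\sim\pi'$ have finite second moments, and let $\tilde Y\sim\pi'*\gamma$. We have

$$\tfrac12\|Y-\nu\|^2+\psi(\nu)=\Phi(Y),\qquad\tfrac12\|\tilde Y-\nu\|^2+\psi(\nu)\ge\Phi(\tilde Y).$$

Subtracting and taking expectations gives

$$\tfrac12\mathbb E\|Y-\nu\|^2-\tfrac12\mathbb E\|\tilde Y-\nu\|^2\le\int u\,d\pi-\int u\,d\pi'.\tag{11}$$

The integrals are finite by Lemma 4.3.

Suppose first that $T$ is compact. For bounded Borel $f$, the function $x\mapsto\mathbb Ef(h(x+Z))$ is continuous, being the convolution of a bounded function with a Gaussian density. So the chain $x\mapsto h(x+Z)$ is a Feller chain on a compact space, and it has an invariant law $\pi$. For this law $\pi'=\pi$, and the right side of (11) vanishes. Proposition 4.4 gives (2) with $\eta=0$.

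For general $T$, fix $\mu_0\in T$ and define $\mu_{k+1}=h(\mu_k+Z_k)$, where the $Z_k$ are independent standard Gaussian vectors. By (1),

$$\|\mu_{k+1}-\mu_k-Z_k\|^2+2\psi(\mu_{k+1})\le\|Z_k\|^2+2\psi(\mu_k).$$

Summing over $k<m$ and using $\psi\ge0$ gives

$$\sum_{k<m}\mathbb E\|\mu_{k+1}-\mu_k\|^2\le4mn+4\psi(\mu_0).$$

Hence $\mathbb E\|\mu_m-\mu_0\|^2\le Am^2$, where $A:=4n+4\psi(\mu_0)$.

For $0<\rho<1$, let

$$\pi:=(1-\rho)\sum_{k\ge0}\rho^k\,\mathrm{Law}(\mu_k).$$

Then $\pi'=(1-\rho)\sum_{k\ge0}\rho^k\,\mathrm{Law}(\mu_{k+1})$. Thus $\pi$ is the mixture of $\pi'$, with weight $\rho$, and the point mass at $\mu_0$, with weight $1-\rho$. This gives condition (i). It also gives

$$\int u\,d\pi-\int u\,d\pi'=(1-\rho)\Big(u(\mu_0)-\int u\,d\pi'\Big)\le(1-\rho)\,u(\mu_0),$$

so by (11), condition (ii) holds with $\Delta=(1-\rho)u(\mu_0)$.

The second moment of $\pi'$ about $\mu_0$ is at most $2A/(1-\rho)^2$. By the Gaussian capacity bound,

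$$I_{\pi'}(1)\le\frac n2\log\Big(1+\frac{2A}{n(1-\rho)^2}\Big).$$

It follows that $\xi\to0$ as $\rho\to1$. Moreover $b_{1+\varepsilon}(\pi)\le4n$, as one sees from the estimator $g(y)=y$. Proposition 4.4 therefore gives

$$\int R_1(h,\mu)\,d\pi(\mu)\le\frac{34}\varepsilon\Big(b_{1+\varepsilon}(\pi)+\frac{4n(1-\rho)}\rho+\xi\Big).$$

Choosing $\rho$ close enough to $1$ proves (2) for all $\varepsilon$ at once.

If the second assertion failed for some $g$, we would have the reverse strict inequality at every $\mu\in T$. Integrating it against $\pi$ would contradict (2). ∎

*Proof of Corollary 1.2.* Let $U$ be an isometry that maps $T$ onto itself. By Lemma 4.3, $h(Uy)=Uh(y)$ for almost every $y$. Since $U(\mu+\sigma Z)$ has the same law as $U\mu+\sigma Z$, we get $R_\sigma(h,U\mu)=R_\sigma(h,\mu)$. So the risk of $h$ is constant on $T$, which proves the first inequality.

For the second, rescale so that $\sigma=1$. The left side of (2) is this constant risk, and $b_{1+\varepsilon}(\pi)\le M_{1+\varepsilon}(T)$. Now let $\eta\to0$. ∎

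We turn to the counterexample. It consists of many well separated clusters, each of which is a sphere of very high dimension. The LSE fits noise on every sphere, and the fluctuations of this fit mislead it about the cluster.

*Proof of Proposition 1.3.* For integers $N$ and $k$ to be chosen, put

$$a:=(1+2\varepsilon)\sqrt{2\log N},\qquad r^2:=18\varepsilon a^2.$$

Write a point of $\mathbb R^{N(k+1)}$ as $N$ blocks $(y_i,w_i)\in\mathbb R\times\mathbb R^k$. Let $T$ consist of the points for which one block satisfies $y_j=a$ and $\|w_j\|=r$, while all other blocks vanish. Permutations of the blocks and rotations of the $w_i$ act transitively, so $T$ is homogeneous. By symmetry we may suppose below that $\mu$ lies in block $1$. Let $G_1,\dots,G_N$ be independent standard Gaussian variables.

Let $g$ find the block with the largest $y_i$, and return the point with entry $a$ in that position and zeros elsewhere. Its loss is $r^2$ if the block is correct, and $r^2+2a^2$ otherwise. At noise level $\sigma$ it chooses a wrong block with probability

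$$\mathbb P\Big(\max_{i\ge2}G_i>G_1+a/\sigma\Big).$$

This probability increases with $\sigma$ and does not depend on $k$. Recall that $\max_{i\ge2}G_i/\sqrt{2\log N}\to1$ in probability. So for $\sigma=1+\varepsilon$ the probability tends to zero as $N\to\infty$. For large $N$, therefore,

$$0<R_1(g,\mu)\le R_{1+\varepsilon}(g,\mu)\le r^2+2\varepsilon a^2=20\varepsilon a^2.\tag{12}$$

All points of $T$ have the same norm. Hence the LSE chooses the block that maximizes $S_i:=ay_i+r\|w_i\|$. Take noise level $1$, fix $N$ and let $k\to\infty$. By the central limit theorem, $\|w_i\|-\sqrt k$ converges in law to $N(0,1/2)$. This is true also for $i=1$, since the mean of $w_1$ has bounded norm. By independence, the vector $(S_i-r\sqrt k)_{i\le N}$ converges in law to

$$\big(a^2\mathbf 1_{\{i=1\}}+a\sqrt{1+9\varepsilon}\;G_i\big)_{i\le N}.$$

So the probability that the LSE chooses a wrong block converges to

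$$\mathbb P\Big(\max_{i\ge2}G_i>G_1+\frac{1+2\varepsilon}{\sqrt{1+9\varepsilon}}\sqrt{2\log N}\Big).$$

Since $(1+2\varepsilon)^2\le1+8\varepsilon$, this tends to one as $N\to\infty$.

Choose $N$ large and then $k$ large, so that (12) holds and the LSE chooses a wrong block with probability at least $1/2$. A wrong block costs $2(a^2+r^2)$. Thus $R_1(h,\mu)\ge a^2$, and comparison with (12) finishes the proof. ∎

It remains to prove the results of Section 2.

*Proof of Theorem 2.1.* Suppose that $\liminf\mathcal C/\log N>1$. Put $\sigma'=(1+\varepsilon)\sigma$, and let $\mathcal C'$ be the corresponding value of $\mathcal C$. Concavity of the logarithm gives $\mathcal C'\ge\mathcal C/(1+\varepsilon)^2$. So we may fix $\varepsilon,\alpha\in(0,1]$ such that $\mathcal C'\ge(1+\alpha)^2\log N$ for all large $N$.

At noise level $\sigma'$ we use Shannon's threshold decoder. Let $\iota(x,y)$ be the logarithm of the ratio of the $N(x,\sigma'^2\mathrm{Id})$ density to the $N(0,(1+\sigma'^2)\mathrm{Id})$ density at $y$. For each $i$, return $X_j$ if $j$ is the unique index with $\iota(X_j,Y_i)>\mathcal C'/(1+\alpha)$. If there is no such unique index, return $0$.

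For the correct index,

$$\iota(X_{\tau(i)},Y_i)=\mathcal C'+\frac12\Big(\frac{\|Y_i\|^2}{1+\sigma'^2}-\|Z_i\|^2\Big).$$

This has mean $\mathcal C'$ and variance $d/(1+\sigma'^2)\le2\mathcal C'$. By Chebyshev's inequality, it exceeds the threshold with probability tending to one. For any other index, $X_j$ is independent of $Y_i$ and $\mathbb Ee^{\iota(X_j,Y_i)}=1$. Such an index exceeds the threshold with probability at most $N^{-1-\alpha}$. Hence each row is decoded correctly with probability $1-o(1)$.

A wrongly decoded row costs at most $4\max_j\|X_j\|^2$, and

$$\mathbb E\max_j\|X_j\|^4=O\big((d+\log N)^2\big)=O(d^2).$$

By the Cauchy–Schwarz inequality, the expected total squared error of this decoder is $o(Nd)$.

Now condition on $X_1,\dots,X_N$. The set of all reorderings of these points is homogeneous, and the LSE on it is $(X_{\hat\tau(i)})_{i\le N}$. The conditional risk of the threshold decoder does not depend on $\tau$, so it bounds the minimax risk at level $\sigma'$. Applying Corollary 1.2 and then averaging over the points gives

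$$\mathbb E\sum_i\|X_{\hat\tau(i)}-X_{\tau(i)}\|^2=o(Nd).\tag{13}$$

For $0<c<1$, the Chernoff bound gives $\mathbb P(\|X_1-X_2\|^2\le2cd)\le(ec)^{d/2}$. Since $\liminf d/\log N>0$, we may fix $c$ so that this is at most $N^{-2}$ for large $N$. The expected number of points that have another point within squared distance $2cd$ is then at most one. A mistake at any other point contributes at least $2cd$ to the sum in (13). So the expected number of mistakes is $o(N)$.

For the converse, let $\tau$ be uniform and suppose that an estimator has expected error fraction $\theta$. The vector $Y=(Y_i)_{i\le N}$ is Gaussian with covariance $(1+\sigma^2)\mathrm{Id}$. Since conditioning reduces differential entropy, $I(\tau;Y\mid X)\le N\mathcal C$. Fano's inequality, applied to each $\tau(i)$, bounds the conditional entropy of $\tau$ given $(X,Y)$ by $N\log2+\theta N\log N$. Hence

$$\log N!\le N\mathcal C+N\log2+\theta N\log N,$$

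and so $\theta\ge1-\mathcal C/\log N-o(1)$. ∎

*Proof of Corollary 2.2.* The first inequality is the optimality of the bitwise decoder. For the second, note that multiplication by a codeword is an isometry preserving $T$, so $T$ is homogeneous. The bitwise decoder commutes with these isometries if ties are broken by a fair coin. Its squared risk therefore equals $4n\beta_{\rm bit}(\sigma)$ at every codeword, and averaging out the coin can only reduce this risk. Thus $M_\sigma(T)\le4n\beta_{\rm bit}(\sigma)$ for every $\sigma$. The risk of the LSE is $4n\beta_{\rm ML}(\sigma)$, and Corollary 1.2 gives the result. ∎
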